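\documentclass[10pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Ex}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\calO}{\mathcal O}
\newcommand{\calW}{\mathcal W}
\newcommand{\calH}{\mathcal H}
\newcommand{\calD}{\mathcal D}
\newcommand{\CR}{\mathcal C}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
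\DeclareMathOperator{\err}{err}

\begin{document}

\title[Quasi-isometric rigidity for generic groups]{Quasi-isometric Rigidity for Generic Finitely Presented Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix any $m\ge2$ and $q\ge1$, and let $G$ be given by $m$ generators and $q$ independent random cyclically reduced relators of length $n$. We prove that, with probability tending to $1$, every quasi-isometry of $G$ is at finite distance from a left translation. Two such groups are quasi-isometric if and only if their presentations agree up to relabeling the generators and reordering, inverting and cyclically permuting the relators. It follows that $G$ is its own abstract commensurator, and that the number of quasi-isometry classes of $m$-generator $q$-relator groups with cyclically reduced relators of length $n$ is asymptotic to
\[
 \frac{(2m-1)^{qn}}{2^{m+q}m!\,q!\,n^q}.
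\]
The proof recognizes the $2$-cells of the Cayley complex as the indecomposable classes in $H^2_c$ for an $\ell^p$-energy, with $p$ just above a critical exponent.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Generic quasi-isometric rigidity}

A group given by a few long random relators remembers its presentation. Kapovich--Schupp--Shpilrain~\cite{KSS06} proved this for one relator, and Kapovich~\cite{Kap26} recently proved it for any fixed number of relators: two generic presentations define isomorphic groups only when they differ by an obvious symmetry. The theorem of~\cite{KSS06} was presented as an analogue of Mostow rigidity. This suggests a much stronger statement, that the presentation is determined by the coarse geometry of the group alone. Already in 2002, Kapovich--Benakli~\cite[Section~17]{KB02} suggested that generic small cancellation groups with Menger curve boundary should be quasi-isometrically rigid.

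The usual methods do not apply to these groups. There are no cyclic splittings to use, and the Menger curve is too homogeneous for topological arguments such as those of~\cite{KK00}. The rigidity theorems of Bourdon--Pajot~\cite{BP00} and Xie~\cite{Xie06} for Fuchsian buildings rest on a Loewner structure on the boundary, and no such structure is known for random groups. Mackay~\cite{Mac16} showed that the conformal dimension of a random few-relator group is $2+o(1)$, which does not distinguish individual groups. For commensurations, Lazarovich--Krishna--Mj~\cite{LKM26} bound the average distortion in residually finite hyperbolic groups with connected boundary and no cut pairs.

We prove quasi-isometric rigidity for every number of generators and every number of relators. Put $A=\{a_1,\dots,a_m\}$, and let $\CR_n$ be the set of cyclically reduced words of length $n$ in $F_m=F(A)$. For a tuple $R=(r_1,\dots,r_q)$ of cyclically reduced words, write $G_R=\langle A\mid R\rangle$, and let $X_R$ be the universal cover of the presentation complex. A \emph{relabeling} is an automorphism of $F_m$ that permutes $A^{\pm1}$.

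\begin{mainthm}[Generic quasi-isometric rigidity]\label{main:rigidity}
There is a set $\calQ$ of tuples, with varying $m\ge2$ and $q\ge1$, having the following properties.
\begin{enumerate}[(1)]
\item For fixed $m,q$, the proportion of $\CR_n^q$ lying in $\calQ$ tends to $1$ as $n\to\infty$. Membership in $\calQ$ is decidable in polynomial time.
\item If $R\in\calQ$, then every quasi-isometry $G_R\to G_R$ is at finite distance from a unique left translation.
\item For $R,S\in\calQ$ the following are equivalent:
\begin{enumerate}[(a)]
\item $G_R$ and $G_S$ are quasi-isometric;
\item $G_R$ and $G_S$ have isomorphic subgroups of finite index;
\item $G_R\cong G_S$;
\item $R$ and $S$ have the same $m$ and $q$, and $S$ is obtained from $R$ by a relabeling, followed by reordering, inverting and cyclically permuting the entries.
\end{enumerate}
\end{enumerate}
\end{mainthm}

The Euler characteristic $1-m+q$ may have any sign. In particular, the theorem covers two-generator one-relator groups and presentations with more relators than generators. The implication (c)$\Rightarrow$(d) is the isomorphism rigidity of~\cite{KSS06,Kap26}, and our proof does not use it. Unlike those papers, we do not obtain an exponential rate of convergence in part~(1).

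\begin{mainthm}[Quasi-isometric groups and commensurators]\label{main:groups}
Let $R\in\calQ$.
\begin{enumerate}[(1)]
\item A finitely generated group is quasi-isometric to $G_R$ if and only if it has a homomorphism to $G_R$ with finite kernel and finite-index image.
\item Every isomorphism between finite-index subgroups of $G_R$ is the restriction of an inner automorphism of $G_R$.
\end{enumerate}
\end{mainthm}

\subsection{A deterministic criterion}

Randomness enters only through subword counts. For a nontrivial reduced word $w$, let $\langle w,r\rangle$ be the number of occurrences of $w$ and $w^{-1}$ in the cyclic word $r$, and put $\langle w,R\rangle=\sum_i\langle w,r_i\rangle$. Logarithms are to base $2$.

\begin{defn}[Equidistributed tuples]\label{def:equi}
Put $\ell=\max_i|r_i|$ and $P=\lceil\log\ell\rceil^2$. Let $t$ be the largest integer with $(2m-1)^{4t}\le\ell$. The tuple $R$ is \emph{equidistributed} if:
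\begin{enumerate}
\item[(R0)] $2\le m\le\log\ell$, $1\le q\le\log\ell$, and $|r_i|\ge\ell/2$ for all $i$;
\item[(R1)] $\langle w,R\rangle\le1$ whenever $|w|>P$;
\item[(R2)] for all $i$ and all reduced $w$ with $1\le|w|\le t$,
\[
 \left|\frac{m(2m-1)^{|w|-1}}{|r_i|}\,\langle w,r_i\rangle-1\right|\le\ell^{-1/10}.
\]
\end{enumerate}
\end{defn}

\begin{thm}[Rigidity criterion]\label{thm:criterion}
There is an absolute constant $\ell_0$ with the following property. Let $R$ and $S$ be equidistributed tuples, possibly with different parameters, each having $\ell\ge\ell_0$. Then every quasi-isometry $G_R\to G_S$ is at finite distance from an isomorphism of $2$-complexes $X_R\to X_S$.
\end{thm}

Here is the idea of the proof. Use the quasi-isometry to place the two complexes $X$ and $Y$ on one vertex set. The cells of either complex generate the same group $H^2_c$. Its elements are represented by circle-valued functions, and so they have a $p$-energy, which we measure in $X$. As $p$ decreases to a critical exponent, the least energy of a nonzero class tends to infinity. The unknown quasi-isometry constant then affects only negligible error terms. We show that a function of nearly least energy, once made harmonic in $Y$, is almost constant along many walls of $Y$. Cutting along these walls splits its class into cells of $Y$ with almost no increase in total energy. Since the cells of $X$ cannot be split, they are cells of $Y$.

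Several ingredients adapt known ideas. The use of $\ell^p$-cohomology and its critical exponents follows~\cite{Gro93,BP03,BK15}. Our limit in $p$ is analogous to that of Bourgain--Brezis--Mironescu~\cite{BBM01}, and Lemma~\ref{lem:open} is modeled on the submultiplicativity of combinatorial modulus~\cite{BK13}. Our walls are randomized versions of those of Wise~\cite{Wis04}. The projection inequalities are those of~\cite{Beh06,BBF15}; see~\cite{ACGH19} for contraction in small cancellation groups. Recovering edges as smallest cuts goes back to Cashen--Macura~\cite{CM11}, and the count in Proposition~\ref{prop:small} is the one behind strict minimality in~\cite{KSS06}. A qualitative coboundary expansion theorem related to Corollary~\ref{cor:expansion} appears in~\cite{LKM26}.

\subsection{Algorithms and enumeration}

\begin{mainthm}[Deciding and counting quasi-isometry classes]\label{main:counting}
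Fix $m\ge2$ and $q\ge1$.
\begin{enumerate}[(1)]
\item There is a linear-time algorithm which, given $q$-tuples $R,S$ in $F_m$ known to lie in $\calQ$, decides whether $G_R$ and $G_S$ are quasi-isometric.
\item The number of quasi-isometry classes of groups $G_R$ with $R\in\CR_n^q$ is asymptotic to $(2m-1)^{qn}/(2^{m+q}m!\,q!\,n^q)$ as $n\to\infty$.
\end{enumerate}
\end{mainthm}

\subsection{Organization}

Section~\ref{sec:prelim} fixes notation. Sections~\ref{sec:geometry} and~\ref{sec:poincare} develop the geometry and analysis of one complex. Section~\ref{sec:energy} introduces the critical energy, and Section~\ref{sec:splitting} contains the main estimate. Theorem~\ref{thm:criterion} is proved in Section~\ref{sec:rigidity}, Theorems~\ref{main:rigidity} and~\ref{main:groups} in Section~\ref{sec:generic}, and Theorem~\ref{main:counting} in Section~\ref{sec:counting}.

\section{Preliminaries}\label{sec:prelim}

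\begin{conv}
Through Section~\ref{sec:rigidity}, all tuples are equidistributed with $\ell\ge\ell_0$. We write $a\lesssim b$ if $a\le(\log\ell)^Cb$ for an absolute constant $C$. We take $\ell_0$ so large that each of the finitely many powers of $\log\ell$ arising in this way is smaller than $\ell^{1/1000}$. Unless stated otherwise, $3/2\le p\le3$. We put
\[
 D=13P,\qquad L=100D,\qquad V=\frac1m\sum_i|r_i|.
\]
Thus $m,q,t,D,L\lesssim1$, $\ell\lesssim V\lesssim\ell$, and $3\le t<L$.
\end{conv}

\subsection{The Cayley complex}

Let $X=X_R$. A \emph{cell} is a $2$-cell, and we fix an orientation of each. The cells lying over one relator form an \emph{orbit}. We write $\dist$ for the path metric of the $1$-skeleton.

By (R1), no relator is a proper power, distinct relators are not conjugate up to inversion, and pieces have length at most $P$. So the presentation satisfies $C'(1/6)$, and $G_R$ is torsion-free and hyperbolic. The boundary of every cell is an isometrically embedded convex cycle~\cite[Lemma~2.15]{GS18}. Hence two distinct cells meet, if at all, in an arc with at most $P$ edges. By Greendlinger's lemma~\cite[Chapter~V]{LS77}, the $1$-skeleton has girth greater than $\ell/4$.

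A short path labeled $w$ lies in exactly $\langle w,r_i\rangle$ cells of the $i$-th orbit. By (R2), a reduced path with $j\le t$ edges therefore lies in
\begin{equation}\label{eq:count}
 (1\pm\ell^{-1/10})\,V(2m-1)^{1-j}
\end{equation}
cells in total.

\subsection{Cochains}

A $1$-cochain $\alpha$ is an antisymmetric function on oriented edges. We write $du$ for the increments of a function $u$ on vertices, and $\delta\alpha(\tau)=\int_{\partial\tau}\alpha$. The cochains dual to an oriented edge $e$ and a cell $\tau$ are $e^*$ and $\tau^*$. A \emph{finite coboundary} is a cochain $\delta\beta$ with $\beta$ integer-valued and finitely supported. Thus $H^2_c(X;\Z)$ is the group of finitely supported integer $2$-cochains modulo finite coboundaries.

A $1$-cochain is \emph{divergence-free} if its values on the edges leaving each vertex sum to zero. A function $u$ is \emph{harmonic} if $du$ is divergence-free. Equivalently, $Mu=u$, where $M$ is the operator that averages over neighbors.

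\section{Projections, shadows and half-walls}\label{sec:geometry}

\subsection{Projections to cells}

For a cell $\tau$ and a set $Z$ of vertices, let $\pi_\tau(Z)$ be the set of vertices of $\tau$ that are nearest to some vertex of $Z$. Put $d_\tau(Z,Z')=\diam\pi_\tau(Z\cup Z')$, where edges and cells are regarded as sets of vertices. This quantity is monotone in both sets and satisfies the triangle inequality.

\begin{lem}[Projection inequalities]\label{lem:proj}
Let $\tau\ne\tau'$ be cells and let $v,w$ be vertices.
\begin{enumerate}[(1)]
\item $\diam\pi_\tau(\tau')\le D$. In particular, $\diam\pi_\tau(v)\le D$.
\item If $d_\tau(v,w)>D$, then every geodesic from $v$ to $w$ contains an edge of $\tau$.
\item If $d_\tau(v,\tau')>2D$, then $d_{\tau'}(v,\tau)\le2D$.
\end{enumerate}
\end{lem}

\begin{proof}
We claim that if a geodesic $\gamma$ from $v$ to $w$ contains no edge of $\tau$, then $\dist(v',w')\le6P$ for all $v'\in\pi_\tau(v)$ and $w'\in\pi_\tau(w)$.

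Take geodesics $\gamma_1$ from $v'$ to $v$ and $\gamma_2$ from $w$ to $w'$. They contain no edge of $\tau$. Choose a path $I$ in $\partial\tau$ from $w'$ to $v'$ and a van Kampen diagram with boundary $\gamma_1\gamma\gamma_2I$, minimizing first the number of faces and then $|I|$. The diagram is reduced, so faces with a common edge map to distinct cells. No face with an edge on $I$ maps to $\tau$, since we could push $I$ across it. Every edge of $I$ lies on a face. Otherwise the boundary would traverse that edge twice, both times within $I$, and we could shorten $I$ by cutting off a subdiagram. So a face shares at most $P$ edges with $I$ or with another face. It shares at most half of its edges with each of the three geodesic sides.

Form the simple planar graph whose vertices are the faces and the four sides, joining a face to each face or side with which it shares an edge. Call a face \emph{wide} if it is adjacent to at least two geodesic sides. Every other face has degree at least $\ell/4P$. Let $C$ be the component of $I$ in the subgraph spanned by $I$ and the faces that are not wide. For each pair of geodesic sides, at most two wide faces are adjacent to both sides and to $C$, because there is no $K_{3,3}$ minor. Hence $C$ has at most six wide neighbors, and at most nine neighbors altogether. Planarity gives $(|C|-1)\ell/4P\le6(|C|+9)$, which forces $C=\{I\}$. Thus at most six faces are adjacent to $I$, and $|I|\le6P$.

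The claim gives (2). A geodesic arc of $\partial\tau'$ consists of an arc in $\tau$ with at most $P$ edges and at most two arcs without edges of $\tau$. This gives (1). For (3), take $w\in\pi_{\tau'}(v)$. Then $d_\tau(v,w)>D$ by (1), so a geodesic from $v$ to $w$ meets $\tau$. Hence $w\in\pi_{\tau'}(v)\cap\pi_{\tau'}(\tau)$, and both sets have diameter at most $D$.
\end{proof}

\subsection{Shadows and weights}

Fix a base vertex $o$, and choose $o_\tau\in\pi_\tau(o)$ for each cell $\tau$. The \emph{shadow} of $\tau$ is
\[
 \Sh(\tau)=\{v:d_\tau(o,v)>20D\}.
\]
The \emph{far arc} $F(\tau)$ is the part of $\partial\tau$ at distance at least $30D$ from $o_\tau$. It has at least $\ell/4$ edges, which we call \emph{far edges}. A cell $\tau$ containing an edge $e$ is a \emph{child} of $e$ if $d_\tau(o,e)\le2D$. A cell is a child of at most $4D$ edges.

\begin{lem}[Nesting of shadows]\label{lem:shadow}
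\begin{enumerate}[(1)]
\item All but at most one of the cells containing an edge $e$ are children of $e$. In particular, $e$ is a far edge of at most one cell, and then all other cells containing $e$ are children.
\item Suppose that $\tau'\ne\tau$ and $d_\tau(o,\tau')>22D$. Then $d_\tau(v,\tau')\le2D$ for all $v\in\Sh(\tau')$, and $\Sh(\tau')\subsetneq\Sh(\tau)$. This applies when $\tau'$ is a child of a far edge of $\tau$.
\item Distinct children of an edge have disjoint shadows.
\end{enumerate}
\end{lem}

\begin{proof}
Two cells containing $e$ that are not children would violate Lemma~\ref{lem:proj}(3) with $v=o$. This proves (1).

In (2) we have $d_{\tau'}(o,\tau)\le2D$. So $v\in\Sh(\tau')$ gives $d_{\tau'}(v,\tau)>18D$, hence $d_\tau(v,\tau')\le2D$, and hence $v\in\Sh(\tau)$. The vertices of $F(\tau)$ lie in $\Sh(\tau)\setminus\Sh(\tau')$.

For (3), a vertex $v$ in both shadows would have $d_\tau(v,\tau')>18D$ and $d_{\tau'}(v,\tau)>18D$.
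\end{proof}

Let $h(v)$ be the least $n$ for which there are vertices $o=v_0,\dots,v_n=v$ with consecutive ones on a common cell. Put $\mu(v)=2^{-h(v)}$. The weight $\mu$ of an edge or cell is the largest weight of its vertices. Within one cell all these weights agree up to a factor $2$.

\begin{lem}[Packing]\label{lem:packing}
For every vertex $v$ we have $\sum_{\tau:\,v\in\Sh(\tau)}\mu(\tau)\le10$.
\end{lem}

\begin{proof}
It suffices to show that the number $N$ of cells with $v\in\Sh(\tau)$ and $\mu(\tau)\ge2^{-n}$ is at most $4n+1$. By Lemma~\ref{lem:proj}(3), one of these cells, say $\tau'$, satisfies $d_\tau(v,\tau')\le2D$ for at least $(N-1)/2$ of the others. Choose a vertex $y$ of $\tau'$ with $h(y)\le n$. Those other cells have $d_\tau(o,y)>18D$. We show that at most $2n$ cells have this property.

Take vertices $o=v_0,\dots,v_k=y$, with $k\le n$, and cells $\tau_i$ containing $v_{i-1},v_i$. If $\tau$ has the property and is none of the $\tau_i$, let $i\ge1$ be the first index with $d_\tau(o,v_i)>4D$. Then $d_\tau(o,v_i)\le5D$, so $d_\tau(v_i,y)>13D$. Suppose that two cells $\tau,\tau''$ give the same $i$. We may assume that $d_\tau(v_i,\tau'')\le2D$. Then $d_\tau(o,\tau'')$ and $d_\tau(y,\tau'')$ both exceed $2D$. Lemma~\ref{lem:proj}(3) now gives $d_{\tau''}(o,y)\le4D$, a contradiction.
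\end{proof}

\subsection{Half-walls}

Let $e$ be a far edge of $\tau$. Put $\calW_0(e)=\{e\}$. For each $e'\in\calW_j(e)$ and each child $\tau'$ of $e'$, choose one of the $L$ edges lying between $L+1$ and $2L$ steps after $e'$ in $\partial\tau'$. It is a far edge of $\tau'$. The chosen edges form $\calW_{j+1}(e)$. We call $\calW(e)=\bigcup_j\calW_j(e)$ a \emph{half-wall}. In a \emph{random} half-wall all choices are uniform and independent.

By Lemma~\ref{lem:shadow}(2)--(3), the cells used in this construction have distinct shadows. So they are distinct, and so are the chosen edges. Therefore $\tau$ contains exactly one edge of $\calW(e)$, each other cell used contains exactly two, and the remaining cells contain none. Moreover, every endpoint $v$ of an edge of $\calW(e)$ satisfies
\begin{equation}\label{eq:wallproj}
 d_\tau(v,e)\le2D.
\end{equation}

Let $N(e)$ be the set of edges at most $2L$ steps from $e$ along $F(\tau)$ or along a child of $e$. Let $U(e)$ be the set of endpoints of edges in $\bigcup_{e'\in\calW(e)}N(e')$.

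\begin{lem}[Cutting]\label{lem:cut}
Let $e_1,e_2$ be more than $2L$ steps apart along $F(\tau)$, let $I\subseteq F(\tau)$ be the arc between them, and choose half-walls $\calW(e_1),\calW(e_2)$. There is a set $H$ of vertices with the following properties.
\begin{enumerate}[(1)]
\item The edges with exactly one endpoint in $H$ are those of $\calW(e_1)\cup\calW(e_2)$.
\item The set $\pi_\tau(H)$ lies within distance $2D$ of $I$. Thus $d_\tau(o,v)\ge28D$ for $v\in H$, and $H\subseteq\Sh(\tau)$.
\item Let $\alpha$ be a real $1$-cochain vanishing on $N(e')$ for all $e'\in\calW(e_1)\cup\calW(e_2)$. Suppose that $\delta\alpha$ vanishes on all cells other than $\tau$ that meet $H$. Then the restriction $\alpha_H$ of $\alpha$ to the edges inside $H$ satisfies $\delta\alpha_H=(\int_I\alpha)\,\tau^*$.
\end{enumerate}
\end{lem}

\begin{proof}
The edges $e_1,e_2$ are at distance at least $60D$. By \eqref{eq:wallproj} and Lemma~\ref{lem:proj}(1), $\tau$ is the only cell used by both half-walls. Their union meets every cell in an even number of edges. Since $X$ is simply connected, it is the edge boundary of a set $H$ with $o_\tau\notin H$. The vertices of $\tau$ in $H$ are those of $I$.

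Let $v\in H$ and $v'\in\pi_\tau(v)\setminus I$. A geodesic from $v'$ to $v$ crosses one of the half-walls, and $v'$ is a nearest point for each of its vertices. So \eqref{eq:wallproj} gives (2).

For (3), a cell not used by the half-walls lies inside or outside $H$. A cell $\tau'\ne\tau$ that is used is cut into two arcs, one inside and one outside $H$. The cochain $\alpha$ vanishes on the two cut edges and on the shorter arc. So $\delta\alpha_H(\tau')$ equals $0$ or $\delta\alpha(\tau')$, and both are zero.
\end{proof}

\begin{rem}\label{rem:clamp}
We will twice use the following case. Let $u$ be a real function with $u\le c_1$ on $U(e_1)$ and $u\ge c_2>c_1$ on $U(e_2)$. Then $e_1,e_2$ are automatically more than $2L$ steps apart. Let $\varphi:\R\to[0,1]$ be continuous, equal to $0$ below $c_1$, equal to $1$ above $c_2$, and affine in between. Then $\alpha=d(\varphi\circ u)$ satisfies $\delta\alpha_H=\pm\tau^*$, and $\alpha_H\equiv d(\one_H\,\varphi\circ u)$ modulo $1$.
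\end{rem}

\begin{lem}[Random half-walls]\label{lem:random}
Let $g\ge0$ be a function on edges, let $u$ be a complex function on vertices, and put $a(e)=\diam u(U(e))$. For random half-walls,
\begin{align}
 \sum_{e\text{ far}}\mu(e)\,\Ex\sum_{e'\in\calW_j(e)}g(e')&\le8^{-j}\sum_{e\text{ far}}\mu(e)g(e),\label{eq:decay}\\
 \sum_{e\text{ far}}\mu(e)\,\Ex\,a(e)^p&\lesssim\sum_e\mu(e)|du(e)|^p.\label{eq:osc}
\end{align}
\end{lem}

\begin{proof}
A far edge $e'$ determines its cell, which is a child of at most $4D$ edges $e$. For each of these, $e'$ is chosen with probability at most $1/L$, and $\mu(e)\le2\mu(e')$. Since $8D/L<1/8$, this proves \eqref{eq:decay} for $j=1$. Iteration gives the general case.

We claim that a given edge $e'$ lies in $N(e)$ for $\lesssim1$ far edges $e$. At most $4L+1$ of them lie on the same far arc as $e'$. In the remaining case, $e\subseteq F(\tau)$ has a child $\tau'$ containing $e'$. Fix an endpoint $v$ of $e'$. Then $d_\tau(e,v)\le D$. This leaves at most $2D$ choices of $e$ for each $\tau$, and it gives $d_\tau(o,v)\ge29D$.

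Let $\tau,\tau''$ be two cells that occur in this way, named so that $d_\tau(v,\tau'')\le2D$. Then $d_\tau(o,\tau'')\ge27D$, so $d_{\tau''}(o,\tau)\le2D$, and so $d_{\tau''}(e,v)\ge27D$. Since $e$ and $v$ lie in $\tau'$, this forces $\tau''=\tau'$. Thus $\tau''$ is the unique cell containing $e'$ that is not a child of $e'$. Hence at most two cells $\tau$ occur, which proves the claim.

Put $b(e)=\max_{e'\in N(e)}|du(e')|$. By the claim, $\sum_{e\text{ far}}\mu(e)b(e)^p\lesssim\sum_e\mu(e)|du(e)|^p$. Following the half-wall outward from $e$ gives $a(e)\le6L\sum_j\max_{e'\in\calW_j(e)}b(e')$. Since $p\le3$, H\"older's inequality yields
\[
 a(e)^p\lesssim\sum_j4^j\sum_{e'\in\calW_j(e)}b(e')^p.
\]
Now apply \eqref{eq:decay} with $g=b^p$.
\end{proof}

\section{A Poincar\'e inequality and small coboundaries}\label{sec:poincare}

\subsection{Harmonic functions}

\begin{lem}[Random forest]\label{lem:forest}
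Delete one uniformly chosen far edge from each cell, independently. The remaining graph is a forest. It contains a given path with $j$ edges with probability at least $1-4j/\ell$.
\end{lem}

\begin{proof}
Each edge is deleted with probability at most $4/\ell$. An embedded cycle bounds a nonzero finite $2$-chain. Choose $\tau$ in the support of this chain with minimal shadow. By Lemma~\ref{lem:shadow}, no other cell of the support contains a far edge of $\tau$. So the cycle contains all far edges of $\tau$, including the deleted one.
\end{proof}

The adjacency operator of a forest with degrees at most $2m$ has $\ell^2$-norm at most $2\sqrt{2m-1}$. Averaging over the random forest gives $\|M\|_2\le(1-4/\ell)^{-1}\sqrt{2m-1}/m\le0.9$. In particular, $G_R$ is nonamenable. By interpolation, $\|M\|_p\le0.9^{2/3}$, so $1-M$ has a uniformly bounded inverse on $\ell^p$. This has three immediate consequences.
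\begin{enumerate}
\item[(H1)] If $g\in\ell^p$, then $\|g\|_p\lesssim\|dg\|_p$.
\item[(H2)] For every $1$-cochain $\alpha\in\ell^p$ there is $g\in\ell^p$ such that $\alpha-dg$ is divergence-free.
\item[(H3)] If $|z|\le1$ and $dz\in\ell^p$, then $u=\lim_nM^nz$ is harmonic, $|u|\le1$, and $\|u-z\|_p\lesssim\|dz\|_p$.
\end{enumerate}

For a real $1$-cochain $\alpha$, let $W_\alpha(\tau)$ be the maximum of $|\int_I\alpha|$ over subarcs $I$ of $F(\tau)$. The factor $\ell^{-1}$ in the next inequality drives the whole proof. It reflects the fact that an increment along one edge must be compensated along the far arc of each child.

\begin{prop}[Poincar\'e inequality]\label{prop:poincare}
Let $\alpha\in\ell^p$ be a real divergence-free $1$-cochain, let $\calO$ be an orbit of cells, and let $\nu$ be either $\mu$ or the constant $1$. Then
\[
 \sum_e\nu(e)|\alpha(e)|^p\lesssim\frac1\ell\sum_{\tau\in\calO}\nu(\tau)\bigl(|\delta\alpha(\tau)|^p+W_\alpha(\tau)^p\bigr).
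\]
\end{prop}

\begin{proof}
Let $\calO(e)$ be the set of cells of $\calO$ containing $e$. The numbers $|\calO(e)|$ agree up to a factor $2$, and $\ell\lesssim|\calO(e)|$. For an oriented edge $e$ and $|j|\le L$, let $A_j\alpha(e)$ be the average over $\tau\in\calO(e)$ of the value of $\alpha$ on the $j$-th edge after $e$ in $\partial\tau$. Here $\partial\tau$ is traversed in the direction of $e$. The kernel of $A_j$ has row sums $1$ and column sums at most $2$.

We use Schur's test. A nonnegative kernel with row sums at most $a$ and column sums at most $b$ has $\ell^p$-norm at most $a^{1-1/p}b^{1/p}$, and both exponents are at least $1/3$. All our kernels are supported on pairs of edges in a common cell. So passing to the $\nu$-weighted $\ell^p$-norm $\|\cdot\|$ costs at most a factor $2$.

Suppose that $|j|<t$. Let $B_j$ be the analogous average over all reduced paths. Since $\alpha$ is divergence-free, $B_j\alpha=(2m-1)^{-|j|}\alpha$. By (R2), the kernel of $A_j$ agrees with the doubly stochastic kernel of $B_j$ up to factors $1\pm3\ell^{-1/10}$. Hence $\|A_j-B_j\|\lesssim\ell^{-1/10}$.

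Suppose that $t\le|j|\le L$. By Lemma~\ref{lem:forest}, the kernel of $A_j$ is at most twice the expectation of its restriction to paths in the random forest. Root each tree of the forest. A reduced path with $|j|+1$ edges either begins with $\lfloor t/2\rfloor$ steps toward the root or ends with $\lfloor t/2\rfloor$ steps away from it. In the first case these steps are determined by the first edge, and in the second case by the last edge. By (R2), the proportion of $\calO(e)$ that follows $\lfloor t/2\rfloor$ prescribed steps is $\lesssim\ell^{-1/8}$. So the restricted kernel is a sum of two kernels, one with row sums $\lesssim\ell^{-1/8}$ and the other with column sums $\lesssim\ell^{-1/8}$. Hence $\|A_j\|\lesssim\ell^{-1/24}$.

Finally, let $A_j'$ be obtained from $A_j$ by keeping only the terms coming from children of $e$. The kernel of $A_j-A_j'$ has row sums $\lesssim\ell^{-1}$, so its norm is $\lesssim\ell^{-1/3}$. Since $L\lesssim1$ and $\sum_{|j|<t}(2m-1)^{-|j|}\ge1$, these estimates give
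\[
 \|\alpha\|\le2\,\Bigl\|\sum_{|j|\le L}A_j'\alpha\Bigr\|.
\]
If $\tau$ is a child of $e$, the complement in $\partial\tau$ of the $2L+1$ edges centered at $e$ is a subarc of $F(\tau)$. So the integral of $\alpha$ over these edges is at most $|\delta\alpha(\tau)|+W_\alpha(\tau)$ in absolute value. Apply Jensen's inequality to the average over $\calO(e)$, and recall that $\tau$ is a child of at most $4D$ edges.
\end{proof}

\subsection{Small coboundaries}

\begin{cor}[Coboundary expansion]\label{cor:expansion}
Let $p=3/2$.
\begin{enumerate}[(1)]
\item No cochain $\tau^*$ equals $\delta\alpha$ with $\alpha\in\ell^p$.
\item Every finite coboundary $k$ equals $\delta\beta$ for a finitely supported integer cochain $\beta$ with $\|\beta\|_p^p\lesssim\ell^{-1}\|k\|_p^p$.
\end{enumerate}
\end{cor}

\begin{proof}
Far arcs have no common edges, so $\sum_\tau W_\alpha(\tau)^p\le\ell^{1/2}\|\alpha\|_p^p$. For divergence-free $\alpha\in\ell^p$, Proposition~\ref{prop:poincare} with $\nu=1$ therefore gives
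\begin{equation}\label{eq:expansion}
 \|\alpha\|_p^p\lesssim\ell^{-1}\|\delta\alpha\|_p^p.
\end{equation}
In (1) we may assume by (H2) that $\alpha$ is divergence-free. But $\int_{\partial\tau}\alpha=1$ gives $\|\alpha\|_p^p\ge\ell^{-1/2}$, contradicting \eqref{eq:expansion}.

For (2), write $k=\delta\beta_0$ with $\beta_0$ integer-valued and finitely supported. Choose $g\in\ell^p$ so that $\alpha=\beta_0-dg$ is divergence-free. Write $g=n+g'$, with $n$ integer-valued and finitely supported and $|g'|\le1/2$. Since $dg\equiv-\alpha$ modulo $1$, the increments of $|g'|$ are bounded by $|\alpha|$. So $\|g'\|_p\lesssim\|\alpha\|_p$ by (H1). Take $\beta=\beta_0-dn=\alpha+dg'$.
\end{proof}

\begin{prop}[Edges are the smallest coboundaries]\label{prop:small}
Let $k\ne0$ be a finite coboundary.
\begin{enumerate}[(1)]
\item We have $\|k\|_1>\ell^{1/2}$.
\item If $k$ takes values in $\{0,\pm1\}$ and $|\supp k|\le5V/4$, then $k=\delta e^*$ for an oriented edge $e$.
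\end{enumerate}
\end{prop}

\begin{proof}
Take $\beta$ as in Corollary~\ref{cor:expansion}(2). Since $\beta\ne0$, we have $\ell\lesssim\|k\|_1^{3/2}$, which gives (1).

In (2), the support of $\beta$ has $n\lesssim1$ edges. Divide it into clusters by the equivalence relation generated by being at distance at most $P$, and write $\beta=\sum\beta_i$ accordingly. Two edges from different clusters lie in at most one common cell. Hence
\[
 |\supp k|\ge\sum_i\bigl(|\supp\delta\beta_i|-n^2\bigr).
\]
By \eqref{eq:count}, it suffices to show that each $\delta\beta_i$ either is an integer multiple of some $\delta e^*$ or has support of size at least $1.3\,V$.

Each cluster has diameter $\lesssim1$. So we can choose a subtree $J$ of diameter at most $\ell/10$ such that $\beta_i$ is supported on edges meeting $J$. We allow ourselves to change $\beta_i$ by the differential of a finitely supported integer function, and choose $J$ minimal. After such a change, $\beta_i$ vanishes on the edges of $J$. Consider its values on the edges leaving $J$, oriented outward.

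Suppose that two such edges start at the same vertex $v$ and have different values. By convexity, a cell containing both meets $J$ only in $v$, so it lies in $\supp\delta\beta_i$. By \eqref{eq:count} there are $(1\pm\ell^{-1/10})V/(2m-1)$ such cells, and different pairs give different cells.

If $J$ is not a single vertex, it has two leaves. At each leaf the $2m-1$ outgoing values are not all equal, since otherwise we could remove that leaf from $J$. So each leaf gives at least $2m-2$ pairs. If $J$ is a single vertex, then either $2m-1$ of the $2m$ values agree and $\delta\beta_i$ is a multiple of some $\delta e^*$, or there are again at least $2(2m-2)$ pairs. Since $2(2m-2)/(2m-1)\ge4/3$, the proof is complete.
\end{proof}

\section{The critical energy}\label{sec:energy}

\subsection{Circle-valued functions}

\begin{lem}[Iteration]\label{lem:iteration}
Let $p>1$ and $N^{p-1}\theta<1$. Suppose that each cell $\tau$ has a finitely supported real $1$-cochain $\beta_\tau$, supported on edges inside $\Sh(\tau)$, with $\sup_\tau\|\beta_\tau\|_p<\infty$. Suppose that $k_\tau=\tau^*-\delta\beta_\tau$ satisfies $\|k_\tau\|_p^p\le\theta$, and that the shadows of the cells in $\supp k_\tau$ lie in $\Sh(\tau)$ and cover no vertex more than $N$ times. Then every $\tau^*$ equals $\delta\alpha$ for some $\alpha\in\ell^p$.
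\end{lem}

\begin{proof}
Put $\beta^0_\tau=\beta_\tau$ and $k^0_\tau=\tau^*$, and define
\[
 \beta^{n+1}_\tau=\sum_{\tau'}k_\tau(\tau')\beta^n_{\tau'},\qquad k^{n+1}_\tau=\sum_{\tau'}k_\tau(\tau')k^n_{\tau'}.
\]
By induction, $\delta\beta^n_\tau=k^n_\tau-k^{n+1}_\tau$. Also $\beta^n_\tau$ is supported inside $\Sh(\tau)$, and $k^n_\tau$ is supported on cells whose shadows lie in $\Sh(\tau)$. So at most $N$ terms of either sum are nonzero at any edge or cell. Each step therefore multiplies $\sup_\tau\|\beta^n_\tau\|_p^p$ and $\sup_\tau\|k^n_\tau\|_p^p$ by at most $N^{p-1}\theta$. Take $\alpha=\sum_n\beta^n_\tau$.
\end{proof}

\begin{cor}\label{cor:upper}
There is $p_1\in(2,3)$ with $\ell^{p_1-2}\lesssim1$ such that every $\tau^*$ equals $\delta\alpha$ for some $\alpha\in\ell^{p_1}$.
\end{cor}

\begin{proof}
Let $\beta_\tau$ be the average of $e^*$ over the edges of $F(\tau)$, oriented along $\partial\tau$. Then $k_\tau$ is supported on at most $2\ell V$ children of far edges, and $|k_\tau|\le4P/\ell$. So $\theta\lesssim\ell^{2-p}$. By Lemma~\ref{lem:shadow}(2)--(3) we can take $N=4D$. Hence Lemma~\ref{lem:iteration} applies with $p_1=2+C\log\log\ell/\log\ell$, for a large absolute constant $C$.
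\end{proof}

Put $\T=\R/\Z$, and let $|\cdot|_\T$ be the distance to $0$. Let $\calD$ be the group of $\T$-valued functions on vertices whose increments tend to $0$ at infinity. Let $\calD_0$ consist of the reductions modulo $1$ of real functions whose increments tend to $0$. Put
\[
 \calH=\calD/\calD_0,
\]
and write $[x]$ for the class of $x\in\calD$. These groups depend only on the bi-Lipschitz class of the metric on the vertex set. If $x-y$ tends to $0$ at infinity, then $[x]=[y]$.

For $x\in\calD$, choose a real $1$-cochain $\alpha$ that lifts $dx$ and tends to $0$. It is unique up to a finitely supported integer cochain, and $\delta\alpha$ is integer-valued and finitely supported.

\begin{lem}\label{lem:H}
The map $x\mapsto\delta\alpha$ induces an isomorphism $\calH\to H^2_c(X;\Z)$.
\end{lem}

\begin{proof}
The cochain $\delta\alpha$ is a finite coboundary exactly when $\alpha$ can be chosen closed. Since $X$ is simply connected, this means that $x\in\calD_0$. A cochain $\alpha$ from Corollary~\ref{cor:upper} is closed modulo $1$, so it lifts $dx$ for some $x\in\calD$. This gives surjectivity.
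\end{proof}

We write $[\tau]\in\calH$ for the class corresponding to $\tau^*$. By Proposition~\ref{prop:small}(1), these classes are nonzero, and $[\tau]\ne\pm[\tau']$ for $\tau\ne\tau'$.

\subsection{Divergence at the critical exponent}

For $x\in\calD$ and $c\in\calH$, put
\[
 E_p(x)=\sum_e|dx(e)|_\T^p,\qquad E_p(c)=\inf_{[x]=c}E_p(x),\qquad s_p=\inf_{c\ne0}E_p(c).
\]
We write $E_p(x;H)$ for the sum over the edges with both endpoints in $H$.

\begin{lem}[Openness]\label{lem:open}
If $s_p<\infty$, then there is $p'<p$ such that every $\tau^*$ equals $\delta\alpha$ for some $\alpha\in\ell^{p'}$.
\end{lem}

\begin{proof}
Take $x$ of finite energy with $[x]\ne0$, and apply (H3) to $e^{2\pi ix}$. The resulting harmonic function is not constant, since otherwise $x$ would converge at infinity. Taking its real or imaginary part, we obtain a nonconstant real harmonic function $u$ with $du\in\ell^p$.

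Fix an orbit $\calO$. By \eqref{eq:osc} and Proposition~\ref{prop:poincare},
\[
 \sum_{\tau\in\calO}\mu(\tau)\sum_{e\subseteq F(\tau)}\Ex\,a(e)^p\lesssim\frac1\ell\sum_{\tau\in\calO}\mu(\tau)W_{du}(\tau)^p,
\]
and the right side is positive and finite. So there is $\tau\in\calO$ with $W=W_{du}(\tau)>0$ such that every far edge of $\tau$ has a half-wall with $a(e)\le W/100$.

Follow $F(\tau)$ from a minimum of $u$ to a maximum. Choose edges $e_1,\dots,e_4$, in this order, at which $u$ has risen by $0$, $W/3$, $2W/3$ and $W$, up to errors of $W/100$. Apply Remark~\ref{rem:clamp} to $(e_1,e_2)$ and to $(e_3,e_4)$. We obtain two cochains in $\ell^p$ with coboundary $\tau^*$. The projections of their supports to $\tau$ are at least $56D$ apart.

Now translate these $2q$ cochains by $G_R$. For every cell $\tau$, one of the translates is a cochain $\beta\in\ell^p$ with $\delta\beta=\tau^*$, supported on edges whose endpoints $v$ satisfy $d_\tau(o,v)\ge28D$. Let $\beta_\tau$ be its restriction to the edges inside the $n$-neighborhood of $\tau$. Then $k_\tau=\delta(\beta-\beta_\tau)$ tends to $0$ in $\ell^p$ as $n\to\infty$, uniformly in $\tau$.

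Let $\tau'\in\supp k_\tau$. The vertices of $\tau'$ are at distance between $n-\ell$ and $n+\ell$ from $\tau$. We have $\Sh(\tau')\subseteq\Sh(\tau)$ by Lemma~\ref{lem:shadow}(2), and $d_{\tau'}(o,\tau)\le2D$. If $v\in\Sh(\tau')$, then by Lemma~\ref{lem:proj}(2) a fixed shortest path from $v$ to $\tau$ contains an edge of $\tau'$. So at most $N=6\ell V$ of these shadows contain $v$, whatever the value of $n$.

Choose $n$ so that $N^{p-1}\sup_\tau\|k_\tau\|_p^p<1$. Up to translation there are finitely many cochains $k_\tau$, each of finite support. So the inequality persists for some $p'<p$, and Lemma~\ref{lem:iteration} applies.
\end{proof}

By Corollary~\ref{cor:expansion}(1), Corollary~\ref{cor:upper} and Lemma~\ref{lem:open}, the set of $p\in[3/2,3]$ with $s_p<\infty$ is an interval $(Q,3]$, where $3/2\le Q<p_1$. For $p>Q$, every class has finite energy.

\begin{prop}[Divergence]\label{prop:divergence}
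We have $s_p\to\infty$ as $p$ decreases to $Q$.
\end{prop}

\begin{proof}
Suppose that $p_j\to Q$, that $[x_j]\ne0$, and that $E_{p_j}(x_j)$ is bounded. Lift $dx_j$ to $\alpha_j$ with $|\alpha_j|\le1/2$. Each cell in $\supp\delta\alpha_j$ contains an edge with $|\alpha_j|\ge1/\ell$. So the cochains $\delta\alpha_j$ have bounded values and supports of bounded size.

After passing to a subsequence, $\delta\alpha_j$ is a sum of translates of fixed finitely supported cochains $k_1,\dots,k_n$, and the distances between these translates tend to infinity. Some $k_i$ has nonzero class. Translate it back to a fixed position and take a pointwise limit of a subsequence of the $\alpha_j$. By Fatou's lemma the limit $\alpha$ lies in $\ell^Q$, and $\delta\alpha=k_i$. Hence $s_Q<\infty$, a contradiction.
\end{proof}

\section{Splitting classes of small energy}\label{sec:splitting}

In this section $X$ and $Y$ are the complexes of two equidistributed tuples. Their vertex sets are identified by a $K$-bi-Lipschitz bijection, so they have the same group $\calH$. We allow $Y=X$.

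\begin{conv}
The energies $E_p$, the number $s_p$ and the exponent $Q$ are those of $X$. Everything else refers to $Y$, including cells, shadows, half-walls, harmonicity, $\ell$ and $\lesssim$. Constants $K_1,K_2$ may depend on $X$, $Y$ and $K$, but constants hidden in $\lesssim$ may not.
\end{conv}

\subsection{Error terms}

Let $x\in\calD$ have $[x]\ne0$ and $E=E_p(x)<\infty$. Put $z=e^{2\pi ix}$, and let $u$ be the harmonic function on $Y$ given by (H3). Define
\[
 \rho(v)=\max\{|z(v')-u(v)|:\dist_Y(v,v')\le K\}.
\]
Then $\rho\le2$, and $\|\rho\|_p^p\le K_1E$ by (H3) and the bi-Lipschitz condition.

\begin{lem}[Restriction]\label{lem:restriction}
Let $\varphi$ be a $\kappa$-Lipschitz map to $\T$, defined on a set containing the values of $z$ and $u$. Let $H$ be a set of vertices, and let $Z$ be the set of endpoints of the edges of $Y$ leaving $H$. Suppose that $\varphi(u)=0$ on $Z$. Then $\one_H\varphi(z)$ and $\one_H\varphi(u)$ lie in $\calD$ and have the same class, and
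\[
 E_p(\one_H\varphi(z))\le E_p(\varphi(z);H)+\kappa^pK_2\sum_{v\in Z}\rho(v)^p.
\]
\end{lem}

\begin{proof}
Each increment of $\one_H\varphi(u)$ in $Y$ is zero or an increment of $\varphi(u)$. Also $z-u$ tends to $0$. This gives the first assertion.

Suppose that an edge of $X$ has exactly one endpoint $v'$ in $H$. A geodesic of $Y$ between its endpoints contains a vertex $v\in Z$. The edge contributes $|\varphi(z(v'))-\varphi(u(v))|_\T^p\le\kappa^p\rho(v)^p$. Each $v$ is used by boundedly many edges of $X$.
\end{proof}

For a half-wall $\calW(e)$, put $\err(e)=K_2\sum_v\rho(v)^p$, where $v$ runs over the endpoints of its edges. The next lemma is the reason for working near the critical exponent.

\begin{lem}[The errors are negligible]\label{lem:error}
If $p>Q$ is sufficiently close to $Q$, then for every $x$ as above and every base vertex,
\[
 \sum_{e\text{ far}}\mu(e)\,\Ex\err(e)\le E/\ell.
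\]
\end{lem}

\begin{proof}
By \eqref{eq:decay}, the left side is at most a constant multiple of $\sum_v\mu(v)\rho(v)^p$, where the constant depends only on $X$, $Y$ and $K$. For every $n$,
\[
 \sum_v\mu(v)\rho(v)^p\le8\,|\{v:h(v)\le n\}|+2^{-n}K_1E.
\]
The first term on the right does not depend on the base vertex, on $x$ or on $p$. First choose $n$ large. Then use $E\ge s_p$ and Proposition~\ref{prop:divergence}.
\end{proof}

For the rest of the section, fix $p\in(Q,3]$ as in Lemma~\ref{lem:error}.

\subsection{The main estimate}

For an orbit $\calO$ of cells of $Y$, put $s^\calO=\inf_{\tau\in\calO}E_p([\tau])$. Thus $s^\calO\ge s_p$.

\begin{prop}[Gradient estimate]\label{prop:gradient}
For every orbit $\calO$ and every base vertex,
\[
 \sum_e\mu(e)|du(e)|^p\lesssim\frac{E}{\ell\,s^\calO}.
\]
\end{prop}

\begin{proof}
Let $u_1=\operatorname{Re}u$. Take $\tau\in\calO$ with $W=W_{du_1}(\tau)>0$. Choose far edges $e_1,e_2$ of $\tau$ containing a minimum and a maximum of $u_1$ on $F(\tau)$, and choose random half-walls from them. Let $a(e_i)$ be defined using $u$.

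Suppose that $a(e_1),a(e_2)\le W/3$. Remark~\ref{rem:clamp} gives a set $H\subseteq\Sh(\tau)$ and a $(3/W)$-Lipschitz function $\varphi$ such that $\one_H\varphi(u_1)$, taken modulo $1$, has class $\pm[\tau]$. By Lemma~\ref{lem:restriction}, $\one_H\varphi(\operatorname{Re}z)$ has the same class, and so
\[
 s^\calO\le(3/W)^p\bigl((2\pi)^pE_p(x;\Sh(\tau))+\err(e_1)+\err(e_2)\bigr).
\]
Otherwise $W\le3\max_ia(e_i)$. In either case,
\[
 W^p\lesssim a(e_1)^p+a(e_2)^p+\frac{E_p(x;\Sh(\tau))+\err(e_1)+\err(e_2)}{s^\calO}.
\]
Take expectations, multiply by $\mu(\tau)$, and sum over $\calO$. Lemma~\ref{lem:packing} gives $\sum_\tau\mu(\tau)E_p(x;\Sh(\tau))\le10E$. Together with \eqref{eq:osc} and Lemma~\ref{lem:error}, this yields
\[
 \sum_{\tau\in\calO}\mu(\tau)W_{du_1}(\tau)^p\lesssim\sum_e\mu(e)|du(e)|^p+\frac E{s^\calO}.
\]
The same holds for $\operatorname{Im}u$. Proposition~\ref{prop:poincare}, applied to both parts, now gives
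\[
 \ell\sum_e\mu(e)|du(e)|^p\lesssim\sum_e\mu(e)|du(e)|^p+\frac E{s^\calO}.
\]
The sum is finite, so it can be absorbed into the left side.
\end{proof}

\begin{prop}[Splitting off a cell]\label{prop:split}
Let $c\ne0$ and $E_p(c)<\ell^{1/3}s_p$. There are a cell $\tau$ of $Y$ and a sign such that
\[
 E_p([\tau])+E_p(c\mp[\tau])\le(1+\ell^{-1/6})E_p(c).
\]
\end{prop}

\begin{proof}
Take any $x$ of class $c$ with $E=E_p(x)<\ell^{1/3}s_p$, and put $\eta=\ell^{-1/5}$.

\emph{Step 1: the argument of $u$.} Proposition~\ref{prop:gradient} gives $\sum_e\mu(e)|du(e)|^p\lesssim\ell^{-2/3}$ for every base vertex. Hence $|du|\le\eta$ on every edge. If the base vertex lies on $\tau$, then $\mu\ge1/2$ on $\tau$. By \eqref{eq:osc}, Lemma~\ref{lem:error} and Markov's inequality, every far edge $e$ of $\tau$ then has a half-wall with
\begin{equation}\label{eq:goodwall}
 a(e)\le\eta,\qquad\err(e)\le8E/\ell.
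\end{equation}
Every vertex lies on such an edge $e$, for a suitable base vertex. The set $U(e)$ is infinite, and $|u|\to1$ at infinity. Hence $|u|\ge1-\eta$ everywhere.

The map $\zeta\mapsto\arg(\zeta)/2\pi\in\T$ is $1$-Lipschitz on $\{|\zeta|\ge1/2\}$. So $y=\arg(u)/2\pi$ has class $c$, and $dy$ has a lift $\alpha$ with $|\alpha|\le|du|\le\eta$. The support of $\delta\alpha$ is finite, and it is nonempty because $c\ne0$.

\emph{Step 2: an outermost cell.} For any base vertex $o'$, choose $\tau\in\supp\delta\alpha$ with minimal shadow. By Lemma~\ref{lem:shadow}(2), every other $\tau'\in\supp\delta\alpha$ has $d_\tau(o',\tau')\le22D$. Now take $o\in\pi_\tau(o')$ as the base vertex. We still have $d_\tau(o,\tau')\le22D$.

Since $|\delta\alpha(\tau)|\ge1$, we have $|\int_{F(\tau)}\alpha|\ge1-60D\eta$. So there are far edges $e_1,e_2$ of $\tau$ such that, for the arc $I$ between them, $|\int_I\alpha|$ is within $62D\eta$ of $1$. The arc $I$ has more than $2L$ edges. Choose half-walls from $e_1,e_2$ satisfying \eqref{eq:goodwall}, and let $H$ be given by Lemma~\ref{lem:cut}. By part (2) of that lemma, no cell of $\supp\delta\alpha$ other than $\tau$ meets $H$.

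\emph{Step 3: cutting.} On $U(e_1)\cup U(e_2)$, the values of $y$ lie in an arc of $\T$ of length $200D\eta$. Let $\psi:\T\to\T$ be the degree-one map that sends this arc to $0$ and is affine on its complement. Its Lipschitz constant is $(1-200D\eta)^{-1}$. It lifts to a map of $\R$ within $200D\eta$ of a translation. So $[\psi(y)]=c$, and the small lift $\alpha'$ of $d(\psi(y))$ has $\delta\alpha'=\delta\alpha$. Also $\int_I\alpha'$ is an integer close to $\int_I\alpha$, so it equals $\pm1$. By Lemma~\ref{lem:cut}(3),
\[
 [\one_H\psi(y)]=\pm[\tau],\qquad[\one_{H^c}\psi(y)]=c\mp[\tau].
\]
Apply Lemma~\ref{lem:restriction} to $H$ and to $H^c$, with the $2$-Lipschitz map $\varphi(\zeta)=\psi(\arg(\zeta)/2\pi)$. Since $\varphi(z)=\psi(x)$, we obtain
\[
 E_p([\tau])+E_p(c\mp[\tau])\le(1-200D\eta)^{-p}E+256E/\ell\le(1+\tfrac12\ell^{-1/6})E.
\]
Choosing $E$ close enough to $E_p(c)$ completes the proof.
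\end{proof}

\begin{cor}[Decomposition into cells]\label{cor:decomposition}
If $E_p(c)\le\ell^{1/100}s_p$, then $c=\sum_{i=1}^n\pm[\tau_i]$ for cells $\tau_i$ of $Y$ with
\[
 \sum_iE_p([\tau_i])\le E_p(c)+\ell^{-1/10}s_p.
\]
\end{cor}

\begin{proof}
Apply Proposition~\ref{prop:split} repeatedly. Each step adds at most $\ell^{-1/6+1/100}s_p$ to the total energy and splits off a class of energy at least $s_p$. So the energy of the remainder drops by at least $s_p/2$. The remainder is zero after at most $2\ell^{1/100}$ steps.
\end{proof}

\begin{cor}[Cells have nearly least energy]\label{cor:comparable}
Let $Y=X$, and suppose also that $p<p_1$. Then $E_p([\sigma])\lesssim s_p$ for every cell $\sigma$ of $X$.
\end{cor}

\begin{proof}
Let $\calO$ be the orbit of $\sigma$. The energy is $G_R$-invariant, so $s^\calO=E_p([\sigma])$. Take $x$ with $[x]\ne0$ and $E_p(x)\le2s_p$. Step~1 of the proof of Proposition~\ref{prop:split} gives a cell $\tau$ with $\sum_{e\subseteq\tau}|du(e)|\ge1$. Put the base vertex on $\tau$. H\"older's inequality and Proposition~\ref{prop:gradient} give
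\[
 1\lesssim\ell^{p-1}\sum_e\mu(e)|du(e)|^p\lesssim\ell^{p-2}s_p/s^\calO.
\]
Finally, $\ell^{p-2}\lesssim1$ by Corollary~\ref{cor:upper}.
\end{proof}

\section{Quasi-isometric rigidity}\label{sec:rigidity}

We keep the identification of the vertex sets of $X$ and $Y$, and mark their parameters by subscripts.

\begin{prop}[Cells correspond to cells]\label{prop:cells}
Suppose that $\ell_X\le\ell_Y^3$. For every cell $\sigma$ of $X$ there is a cell $\tau$ of $Y$ with $[\sigma]=\pm[\tau]$.
\end{prop}

\begin{proof}
Choose $p$ so close to $Q$ that Section~\ref{sec:splitting} applies to both pairs $(X,Y)$ and $(X,X)$. Corollary~\ref{cor:comparable} gives $E_p([\sigma])\le\Lambda s_p$, where $\Lambda\ge1$ is a fixed power of $\log\ell_X$. Corollary~\ref{cor:decomposition} in $Y$ gives $[\sigma]=\sum_{i=1}^n\pm[\tau_i]$, with $\sum_iE_p([\tau_i])\le2\Lambda s_p$. In particular, $n\le2\Lambda$.

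Now apply Corollary~\ref{cor:decomposition} in $X$ to each nonzero class $[\tau_i]$. We obtain cells $\sigma_1,\dots,\sigma_{n'}$ of $X$, with $n'\ge n$, such that $[\sigma]=\sum_j\pm[\sigma_j]$ and
\begin{equation}\label{eq:final}
 \sum_jE_p([\sigma_j])\le E_p([\sigma])+\bigl(\ell_Y^{-1/10}+2\Lambda\ell_X^{-1/10}\bigr)s_p<E_p([\sigma])+s_p.
\end{equation}
So $n'\le2\Lambda$. The finite coboundary $\sigma^*-\sum_j\pm\sigma_j^*$ has $\ell^1$-norm at most $2\Lambda+1$, and therefore vanishes by Proposition~\ref{prop:small}(1). Thus $\sigma$ is one of the $\sigma_j$. Any further term would have energy at least $s_p$, contradicting \eqref{eq:final}. Hence $n=n'=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Put $X=X_R$ and $Y=X_S$. By Whyte's theorem~\cite{Why99}, every quasi-isometry between nonamenable finitely generated groups is at finite distance from a bi-Lipschitz bijection. Use such a bijection to identify the vertex sets.

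\emph{Cells.} By symmetry we may assume that $\ell_X\le\ell_Y$. Proposition~\ref{prop:cells} gives an injection from the cells of $X$ to the cells of $Y$ that preserves classes up to sign. It turns the coboundary of an edge of $X$ into a nonzero finite coboundary on $Y$ of $\ell^1$-norm at most $2V_X$. Proposition~\ref{prop:small}(1) then gives $\ell_Y\le4V_X^2\le\ell_X^3$. So Proposition~\ref{prop:cells} also applies with $X$ and $Y$ interchanged, and the injection is a bijection. After reorienting cells, it preserves classes. Hence it identifies the finite coboundaries on $X$ with those on $Y$.

\emph{Edges.} The situation is again symmetric, so assume that $V_X\le V_Y$. By \eqref{eq:count} and Proposition~\ref{prop:small}(2), the coboundary of each edge of $X$ is the coboundary of an edge of $Y$. Comparing supports gives $V_Y\le1.1\,V_X$, so the converse holds as well.

In either complex, two adjacent edges lie in $(1\pm\ell^{-1/10})V/(2m-1)$ common cells. Suppose that two nonadjacent edges lie in more than one common cell. By convexity, all these cells contain a fixed path with at least three edges. So there are at most $(1+\ell^{-1/10})V/(2m-1)^2$ of them. It follows that distinct edges lie in distinct sets of cells. It also follows that two distinct edges are adjacent exactly when their number of common cells exceeds half the maximum over all pairs of distinct edges. We therefore obtain a bijection of edges that preserves adjacency and incidence with cells.

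The graphs have no triangles, so their vertices correspond to the maximal families of pairwise adjacent edges. Hence the bijection is induced by an isomorphism of complexes $\Phi:X\to Y$, and $[\Phi\sigma]=\pm[\sigma]$ for every cell $\sigma$.

\emph{Finite distance.} Choose representatives $x_\sigma\in\calD$ of the classes $[\sigma]$, equivariantly under $G_R$. There is $n$, independent of $\sigma$, such that the increments of $x_\sigma$ in $Y$ are smaller than $1/\ell_Y$ outside the $n$-neighborhood of $\sigma$. So $[\sigma]$ is represented on $Y$ by an integer cochain with uniformly bounded values, supported in a ball of uniformly bounded radius around a vertex of $\sigma$. Up to the action of $G_S$, there are finitely many pairs consisting of a vertex and such a cochain. Each of these cochains represents $\pm[\tau]$ for at most one cell $\tau$. Hence $\Phi\sigma$ lies at uniformly bounded distance from $\sigma$. Every vertex lies on a cell, so $\Phi$ is at finite distance from the given bijection.
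\end{proof}

\section{The generic rigidity class}\label{sec:generic}

\begin{defn}[The class $\calQ$]\label{def:Q}
A tuple $R$ belongs to $\calQ$ if it is equidistributed, has $\ell\ge\ell_0$, and satisfies:
\begin{enumerate}
\item[(Q1)] the numbers $\langle a,R\rangle$, $a\in A$, are distinct;
\item[(Q2)] $\langle xy,R\rangle\ne\langle x^{-1}y,R\rangle$ for all $x,y\in A^{\pm1}$ with $y\ne x^{\pm1}$;
\item[(Q3)] the relabeling $\iota$ that inverts every generator does not send $r_1$ to a cyclic permutation of any $r_j^{\pm1}$.
\end{enumerate}
\end{defn}

\begin{lem}[No extra symmetries]\label{lem:aut}
If $R\in\calQ$, then every automorphism of the complex $X_R$ is a left translation.
\end{lem}

\begin{proof}
An automorphism preserves the number of cells containing each path. By (Q1), it preserves or inverts the label of each oriented edge. By (Q2) and the identity $\langle w,R\rangle=\langle w^{-1},R\rangle$, it behaves in the same way on any two adjacent edges labeled by different generators. Since $m\ge2$, it therefore behaves in the same way on all edges. It cannot invert all labels, by (Q3). An automorphism preserving all labels is a left translation.
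\end{proof}

\begin{prop}[Genericity]\label{prop:generic}
Fix $m\ge2$ and $q\ge1$. Let $r_1,\dots,r_q$ be independent uniformly random cyclically reduced words of prescribed lengths in $[\ell/2,\ell]$, the largest being $\ell$. Then $R\in\calQ$ with probability tending to $1$ as $\ell\to\infty$, uniformly in the lengths.
\end{prop}

\begin{proof}
Condition (R0) holds for large $\ell$. By the overlap estimate of~\cite[Corollary~5.3]{Kap26}, condition (R1) fails with probability at most $4(q\ell)^2(2m-2)^{-P/18}$, which tends to $0$.

A uniform cyclically reduced word is obtained from the stationary nonbacktracking Markov chain by conditioning on an event of probability at least $2/3$. So it suffices to bound the remaining failure probabilities for the chain. Cyclic and linear counts of a word $w$ differ by at most $2|w|$.

For $|w|\le t$, the count of $w$ has mean $\lambda\ge c\ell^{3/4}$, where $c>0$ depends only on $m$. Its variance is $O(t\lambda)$, because the chain mixes exponentially. By Chebyshev's inequality, a relative deviation of $\frac12\ell^{-1/10}$ has probability $O(t\ell^{1/5-3/4})$. There are $O(\ell^{1/4})$ such words, so (R2) fails with probability tending to $0$.

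For one relator, each difference $\langle a,r\rangle-\langle b,r\rangle$ or $\langle xy,r\rangle-\langle x^{-1}y,r\rangle$ is, up to a bounded error, a mean-zero additive functional of a finite irreducible aperiodic chain. It has nonzero sum around a cycle, namely the cyclic word $a$ or $xy$, so its asymptotic variance is positive. By the central limit theorem, the probability that it lies in a given interval of bounded length tends to $0$, uniformly in the interval. Conditioning on the other relators gives (Q1) and (Q2).

If (Q3) fails with $j\ne1$, then $r_j$ is determined by $r_1$, a shift and a sign. If it fails with $j=1$, then $r_1$ is determined by a shift, a sign and a block of at most $|r_1|/2+1$ consecutive letters. Both events have exponentially small probability.
\end{proof}

\subsection{Proof of generic quasi-isometric rigidity}

\begin{proof}[Proof of Theorem~\ref{main:rigidity}]
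Proposition~\ref{prop:generic} gives genericity. The conditions defining $\calQ$ can be checked by polynomially many subword comparisons. This proves (1).

Theorem~\ref{thm:criterion} and Lemma~\ref{lem:aut} give existence in (2). If left translation by $g$ is at finite distance from the identity, then $g$ has a finite conjugacy class. Since $G_R$ is torsion-free, hyperbolic and nonamenable, this forces $g=1$. Uniqueness follows.

In (3), only (a)$\Rightarrow$(d) needs proof. Theorem~\ref{thm:criterion} gives an isomorphism $\Phi:X_R\to X_S$, and we may assume that $\Phi(1)=1$. By Lemma~\ref{lem:aut}, conjugation by $\Phi$ carries $G_R$ onto $G_S$. It sends $g$ to the translation taking $1$ to $\Phi(g)$. So $\Phi$ is a group isomorphism. It maps the neighbors of $1$ bijectively to the neighbors of $1$. Hence the numbers of generators agree, and $\Phi$ is induced by a relabeling. Since $\Phi$ maps cells to cells, this relabeling carries the cyclic permutations of $R^{\pm1}$ onto those of $S^{\pm1}$. By (R1), distinct entries of a tuple are not conjugate up to inversion, and (d) follows.
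\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:groups}]
The ``if'' part of (1) is clear. Let $\Gamma$ be quasi-isometric to $G_R$. The left action of $\Gamma$ on itself gives a proper cobounded quasi-action on $G_R$ by quasi-isometries with uniform constants. By Theorem~\ref{main:rigidity}(2), each is at finite distance from a unique translation, and this defines a homomorphism $\Gamma\to G_R$. These distances are uniformly bounded. Indeed, every vertex is a coarse center of an ideal triangle, and the Morse lemma applies to its sides. So the resulting action of $\Gamma$ by translations is proper and cobounded. Hence the kernel is finite and the image has finite index.

For (2), an isomorphism $\phi$ between finite-index subgroups defines a quasi-isometry of $G_R$. It is at finite distance from translation by some $g$. For $\gamma$ in the domain of $\phi$, the translations by $\phi(\gamma)g$ and by $g\gamma$ are then at finite distance. Hence $\phi(\gamma)=g\gamma g^{-1}$.
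\end{proof}

\section{Algorithms and enumeration}\label{sec:counting}

\begin{proof}[Proof of Theorem~\ref{main:counting}]
For fixed $m,q$, condition (d) of Theorem~\ref{main:rigidity}(3) amounts to boundedly many tests for equality of cyclic words. Each test takes linear time by string matching. This proves (1).

For (2), recall that $|\CR_n|\sim(2m-1)^n$. By Theorem~\ref{main:rigidity}, the class $\calQ$ contains $(1-o(1))|\CR_n|^q$ tuples of $\CR_n^q$. At most $2^mm!\,q!\,(2n)^q$ of them define groups in any one quasi-isometry class. This gives the lower bound. The number of quasi-isometry classes is at most the number of isomorphism types. By the enumeration theorem of~\cite{Kap26}, that number is asymptotic to $(2m-1)^{qn}/(2^{m+q}m!\,q!\,n^q)$, which gives the upper bound.
\end{proof}

\section{Disclosure of AI use}

This paper was written by an AI system. Its proofs have not been independently refereed.

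\end{document}
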